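\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,enumerate}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Lin}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth surfaces whose mean curvature flows take every shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that mean curvature flow from smooth initial data can be as non-unique as the avoidance principle allows. Given $\epsilon>0$ and finitely many closed embedded surfaces in $\R^3$, of any genus and knot type, we construct a single smooth closed connected surface whose weak flows include, for each given surface, one that follows its smooth flow to within $\epsilon$ from time $\epsilon$ on. Each of these outcomes is also produced by arbitrarily small smooth perturbations of the initial surface. We likewise obtain smooth surfaces in the unit ball whose level set flow contains the ball of radius $1-\epsilon$ before time $\epsilon$. The proof uses a lattice of the two-ended self-shrinkers of Ketover and Ilmanen--White as independent switches.
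\end{abstract}
\maketitle

\section{Introduction}

A family of surfaces $M_t\subset\R^3$ is a \emph{mean curvature flow} (MCF) if its normal velocity equals its mean curvature vector:
\begin{equation}
(\partial_t x)^\perp=\vec H .
\end{equation}
A closed embedded surface has a unique smooth flow up to a first singular time. Afterwards it can be continued as a Brakke flow \cite{Br}. The supports of all such continuations lie in the \emph{level set flow} (\cite{CGG}, \cite{ES}), which is said to \emph{fatten} if it develops an interior.

Evans--Spruck \cite{ES} conjectured that smooth closed surfaces never fatten, and Angenent--Chopp--Ilmanen \cite{ACI} found numerical evidence to the contrary. Ketover \cite{K} and Ilmanen--White \cite{IW} settled the question by constructing self-shrinkers asymptotic to a very flat double cone. Such a cone can evolve either by separating into two sheets or by opening a hole. Closed examples are given in \cite{IW}, and also follow from \cite{K} by the work of Lee--Zhao \cite{LZ} and Chodosh--Daniels-Holgate--Schulze \cite{CDHS}. More recently, Hoffman--Mart\'in--White \cite{HMW} found cones of self-shrinkers with resolutions of arbitrarily large genus, and Chen \cite{Ch} realized these in closed flows.

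These results concern the different ways of resolving one singular point. They leave open how far apart the continuations can be, and hence how much of its future a smooth surface determines. In this paper we show that it may determine essentially nothing.

Our main result is the following.

\begin{thm}[Universal initial surfaces]\label{main}
Let $N^1,\dots,N^n\subset\R^3$ be closed embedded surfaces whose flows $N^i_t$ are smooth for $0\le t\le T_i$. Let $\epsilon>0$ and $k\in\mathbb N$. There is a smooth, closed, connected, embedded surface $M\subset\R^3$ such that the following hold for every $i$:
\begin{enumerate}[(a)]
\item There is a unit-regular integral Brakke flow starting from $M$ which for $t\in[\epsilon,T_i]$ is smooth, has multiplicity one, and is a normal graph over $N^i_t$ with $C^k$ norm at most $\epsilon$.
\item There are surfaces arbitrarily $C^\infty$-close to $M$ whose level set flow is such a graph for $t\in[\epsilon,T_i]$.
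\end{enumerate}
\end{thm}

The $N^i$ may be disconnected or empty, and they may intersect each other. Thus one smooth surface can turn, in an arbitrarily short time, into an almost round unit sphere, into a tube around a trefoil knot, or into nothing at all.

Part (b) involves no choice of weak solution, since the level set flow contains them all. It shows that no rule for selecting a continuation can be even approximately continuous at $M$. This should be compared with the well-posedness of the flow for generic surfaces (\cite{CCMS}, \cite{CCS}, \cite{BK}).

\subsection{Size of the fat set}
For $E\subset\R^3$ and $\rho>0$ put
\[
[E]_\rho=\{x:\dist(x,E)\le\rho\},\qquad [E]_{-\rho}=\{x:\overline B_\rho(x)\subset E\}.
\]
A \emph{domain} is a compact subset of $\R^3$ with smooth boundary. The complement of the level set flow of its boundary consists of two open sets, the inside $U^+_t$ and the outside $U^-_t$. We call them the \emph{phases}.

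By the avoidance principle, a domain lying between two sets stays between their flows. In general there is no other restriction.

\begin{thm}[Converse to the avoidance principle]\label{main2}
There is a constant $\Lambda$ with the following property. Let $X\subset Y\subset\R^3$ be compact and $\ell>0$. There are a time $0<T\le\Lambda\ell^2$ and a domain $\Omega$ with $X\subset\Omega\subset[Y]_{\Lambda\ell}$ such that, for \emph{every} set $E$ with $X\subset E\subset Y$, there are domains arbitrarily $C^\infty$-close to $\Omega$ whose phases satisfy
\begin{equation}\label{target}
[E]_{-\Lambda\ell}\subset U^+_T,\qquad \R^3\setminus[E]_{\Lambda\ell}\subset U^-_T .
\end{equation}
If $X=\emptyset$, $Y=\overline B_1$ and $\ell\le1$, then $\partial\Omega$ can be taken connected and of area at most $\Lambda/\ell$.
\end{thm}

\begin{cor}[Total fattening]\label{total}
At time $T$ the level set flow of $\partial\Omega$ contains $[Y]_{-\Lambda\ell}\setminus[X]_{\Lambda\ell}$. In particular, for each $\epsilon>0$ there is a smooth closed connected surface in $B_1$ whose level set flow contains $B_{1-\epsilon}$ at some time less than $\epsilon$.
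\end{cor}

\begin{rmk}
The surface $M$ depends on $\epsilon$, and its area and genus are large. We do not address the least genus for which fattening occurs.
\end{rmk}

\subsection{Sketch}
Slice a ball into horizontal layers of thickness $\ell$, alternately inside and outside. Pinch each layer at a lattice of points, so that near each of them its boundary is the flat double cone of \cite{K}, \cite{IW}. We call the result a \emph{foam} and the pinch points \emph{switches}.

Giving a switch to the phase of its own layer makes the layer heal. Giving it to the other phase opens a hole which consumes the layer. So if all switches in some region are given to the inside, the inside layers heal, the outside layers disappear, and after a time of order $\ell^2$ the region is solid. The opposite choice empties it. The opening of holes is the mechanism behind fattening in \cite{ACI} and \cite{IW} (cf.\ \cite{W1}). We prove a localized version with explicit barriers.

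It remains to reach the foam from smooth data and to operate the switches independently. All the singularities must form at exactly the same time, because a choice made at one is felt instantly at the others. Closed flows with one prescribed conical singularity were constructed in \cite{LZ} and \cite{CLSZ} by Wa\.zewski's method. We instead invert the linearized flow in weighted spaces, which allows any number of singular points and prescribes the whole singular time slice up to a small error. Chen \cite{Ch} uses a similar patching of inner and outer inverses to flow out of a cone.

We then perturb the initial surface outward near some switches and inward near the others. One-sided perturbations are the basic tool of \cite{CCMS} and \cite{CDHS}. Ours changes sign, so we must show that its growth at one singular point does not spoil its sign at another.

Finally, the surface that emerges could a priori consist of several nearly coincident sheets. We arrange that over one small horizontal disk only a single sheet of the foam survives. The constancy theorem spreads multiplicity one to the whole surface, and smooth closeness follows.

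Section \ref{prelim} collects the results we quote. In Section \ref{realize} we construct flows with many conical singularities, and in Section \ref{steer} we perturb them. Section \ref{foam} contains the foam and the barriers. We prove Theorem \ref{main2} in Section \ref{exist} and Theorem \ref{main} in Section \ref{smooth}. Section \ref{appendix} is an appendix on the linearized flow along the self-shrinker.

\section{Weak flows and the doubled plane}\label{prelim}
In this section we fix notation and state the known results that we use. We write $x=(x',z)\in\R^2\times\R$ and $r=|x'|$.

\subsection{Level set flow}
Where $\nabla\varphi\ne0$, set
\[
\F\varphi=\Delta\varphi-\nabla^2\varphi(\nu,\nu),\qquad\nu=\nabla\varphi/|\nabla\varphi| .
\]
This is the trace of $\nabla^2\varphi$ on $\nu^\perp$. Given a domain $\Omega$ and an initial time, let $u$ be the viscosity solution of $u_t=\F u$ whose initial value is the truncated signed distance to $\partial\Omega$, positive inside. The phases are $U^\pm=\{\pm u>0\}$, and the level set flow is $\{u=0\}$. We call $\Omega$ \emph{non-fattening} if $\{u=0\}$ has empty interior in spacetime. The following facts come from the comparison principle (\cite{CGG}, \cite{ES}). Here $U$ is either phase.
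\begin{enumerate}[(L1)]
\item If $B_R(x)\subset U_t$ and $0\le 4s<R^2$, then $B_{\sqrt{R^2-4s}}(x)\subset U_{t+s}$.
\item A compact subset of $U$ remains in that phase when $\Omega$ is slightly perturbed.
\item All but countably many of the nearby parallel surfaces of $\partial\Omega$ bound non-fattening domains.
\end{enumerate}

The indicator function of a phase is a viscosity supersolution \cite{BSS}. Considering a first point of contact gives the usual barrier principle.

\begin{lemma}[Barriers]\label{barrier}
Let $U$ be a phase and let $D\subset\R^3\times[t',t'']$ be compact, with $D_{t'}\subset U_{t'}$. Suppose that at each point of the relative boundary of $D$ with $t>t'$, one of the following holds:
\begin{enumerate}[(i)]
\item the point lies in $U$;
\item near the point $D=\{\varphi\ge0\}$ for a smooth $\varphi$, and at the point $\nabla\varphi\neq0$ and $\varphi_t<\F\varphi$.
\end{enumerate}
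Then $D\subset U$.
\end{lemma}

For $\varphi=R(z,t)-r$, the inequality in (ii) reads
\begin{equation}\label{rot}
R_t<\frac{R_{zz}}{1+R_z^2}-\frac1R .
\end{equation}
The phase $U^-$ always contains the complement of a large ball. When dealing with it we tacitly intersect unbounded sets with a larger ball.

\subsection{Brakke flows}
An integral Brakke flow is \emph{unit-regular} if it is smooth in a spacetime neighborhood of each point of Gaussian density one.
\begin{enumerate}[(B1)]
\item There are unit-regular integral Brakke flows starting from $\Ha\mres\partial\Omega$ whose spacetime supports are $\partial U^+$ and $\partial U^-$ (\cite[Appendix B]{HW}). We call them the \emph{outermost flows}.
\item A sequence of unit-regular integral Brakke flows with bounded mass has a subsequence converging to another such flow. The convergence is smooth wherever the limit is smooth with multiplicity one (\cite{I}, \cite{W2}, \cite{SW}).
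\item For a Brakke flow $\mu_t$, a function $0\le\phi\in C^2_c$, and $t'<t''$, Brakke's inequality (\cite{Br}, \cite{I}) gives
\begin{gather}
\mu_{t''}(\phi)\le\mu_{t'}(\phi)+2\int_{t'}^{t''}\!\!\int|\nabla^2\phi|\,d\mu_t\,dt,\label{mass1}\\
\mu_{t''}(B_R(x))\le8\,\mu_{t'}(B_{2R}(x))\quad\text{if }t''-t'\le R^2/4.\label{mass2}
\end{gather}
\end{enumerate}

\subsection{The doubled plane}
A surface $\Sigma$ is a \emph{self-shrinker} if $\Sigma_t=\sqrt{-t}\,\Sigma$, $t<0$, is a MCF.

\begin{thm}[Ketover {\cite[Theorem 1.1]{K}}, Ilmanen--White \cite{IW}]\label{shrinker}
There is a connected, properly embedded self-shrinker $\Sigma\subset\R^3$ such that, as $t\to0$, the surfaces $\Sigma_t$ converge smoothly with multiplicity one, away from the origin, to a cone
\[
\{z=\pm h(x')\}.
\]
Here $h$ is homogeneous of degree one, and on $\R^2\setminus\{0\}$ it is smooth and satisfies $0<h\le r/200$.
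\end{thm}

This is the surface $\Sigma_g$ of \cite{K} for any large $g$. Its two ends are mirror images and are graphical, and their links tend to the equator as $g\to\infty$. The cone has no vertical tangent plane, by the strong maximum principle for the vertical component of the normal. We fix $\Sigma$ for the rest of the paper.

Put $\varrho=(|x|^2+|t|)^{1/2}$. The flow $\Sigma_t$ is scale invariant, and it is smooth up to $t=0$ away from the origin. Hence it has \emph{bounded geometry at scale $\varrho$}: we have $|\nabla^jA|\le C_j\varrho^{-1-j}$, and the normal exponential map is an embedding on vectors of length less than $c\varrho$.

\section{Flows with many conical singularities}\label{realize}
In this section we show that any surface with finitely many singular points modeled on the cone of $\Sigma$ is, up to a small error, the first singular time slice of a smooth flow.

A \emph{conical domain} is a compact set $\hat\Omega$ which is a smooth domain away from a finite set $\Pp$, and which near each $p\in\Pp$ agrees with $p+\{|z|\le h\}$ or with $p+\{|z|\ge h\}$. Fix $\delta>0$ so that this description holds in the balls $B_{8\delta}(p)$ and these balls are disjoint. Let $\xi=|x-p|$ on $B_{6\delta}(p)$. Extend $\xi$ smoothly, with values in $[6\delta,8\delta]$ elsewhere and constant outside the larger balls. Along flows near $\partial\hat\Omega$ we use the weight
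\[
\varrho=(\xi^2+|t|)^{1/2}.
\]

\begin{thm}[Prescribing the singular time slice]\label{realization}
Let $\hat\Omega$ be a conical domain and $\eta>0$. There is a smooth MCF $M_t=\partial\Omega_t$, $-t_1\le t<0$, of boundaries of domains, such that:
\begin{enumerate}[(i)]
\item $M_t$ has bounded geometry at scale $\varrho$.
\item The flow extends smoothly to $t=0$ away from $\Pp$. Its limit $M_0$ is the union of $\Pp$ and the normal graph over $\partial\hat\Omega\setminus\Pp$ of a function $v$ with $|v|/\xi+|\nabla v|\le\eta$.
\item Up to isotopy, $\Omega_t$ is obtained from $\hat\Omega$ by replacing the cone near each $p\in\Pp$ with a scaled copy of $\Sigma\cap B_R$, for $R$ large.
\end{enumerate}
\end{thm}

Fix $\alpha\in(0,1)$. On a family of surfaces with bounded geometry at scale $\varrho$, let $C^j_\gamma$ be the space of functions with finite norm
\[
\|f\|_{j,\gamma}=\sup_{(x,t)}\varrho(x,t)^{-\gamma}\|f\|_{C^{j,\alpha}(Q(x,t))}.
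\]
Here $Q(x,t)$ is the backward parabolic cylinder of radius $c\varrho(x,t)$ in the family, cut off at the initial time if there is one. The parabolic H\"older norm is computed after rescaling this radius to one.

The linearization of MCF is $\Lin=\partial_t-\Delta-|A|^2$, where $\partial_t$ is the normal time derivative. We prove the following in Section \ref{appendix}.

\begin{prop}\label{model}
For some $\beta\in(1,2)$, the operator $\Lin:C^2_\beta\to C^0_{\beta-2}$ on $\{\Sigma_t\}_{t<0}$ has a bounded linear right inverse $\mathcal R_\Sigma$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{realization}]
\emph{Step 1: Approximate solution.}
Let $H$ be the scalar mean curvature of $\partial\hat\Omega$, with $\vec H=H\nu$. For small $|t|$ and away from $p$, the surface $p+\Sigma_t$ is the normal graph over the cone of a function $\omega$. This function is smooth up to $t=0$, where $\omega=0$ and $\omega_t=H$. Let $\zeta$ be a cutoff equal to $1$ on the balls $B_{6\delta}(p)$ and supported in the balls $B_{7\delta}(p)$.

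Define $\overline M_t$ to be $p+\Sigma_t$ in $B_{5\delta}(p)$, and elsewhere the normal graph of $\zeta\omega+(1-\zeta)tH$ over $\partial\hat\Omega$. For $t\in[-t_0,0)$ with $t_0$ small, these are closed embedded surfaces with bounded geometry at scale $\varrho$.

For a function $v$ on $\{\overline M_t\}$, let $\mathcal N(v)$ be the normal velocity minus the mean curvature of its normal graph. The function $\mathcal N(0)$ vanishes on $\{\xi<5\delta\}$, is smooth up to $t=0$, and vanishes at $t=0$. Write
\[
\mathcal N(v)=\mathcal N(0)+\Lin v+\mathcal Q(v),
\]
where $\Lin$ is the linearization. On $\{\xi<5\delta\}$ it is the operator of Proposition \ref{model}. Away from $\Pp$ it is uniformly parabolic, with coefficients smooth up to $t=0$.

On each rescaled cylinder, $\varrho\,\mathcal N(v)$ is a uniformly smooth function of $v/\varrho$, $\nabla v$, $\varrho\nabla^2v$ and $\varrho\,\partial_tv$. The H\"older norms of these quantities are at most $C\varrho^{\beta-1}\|v\|_{2,\beta}$. As $\beta>1$ and $\varrho$ is bounded, for small $v,\tilde v$ we get
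\begin{equation}\label{quad}
\|\mathcal Q(v)-\mathcal Q(\tilde v)\|_{0,\beta-2}\le C\big(\|v\|_{2,\beta}+\|\tilde v\|_{2,\beta}\big)\|v-\tilde v\|_{2,\beta}.
\end{equation}

\emph{Step 2: Right inverse.}
We claim that for small $t_0$ the operator $\Lin:C^2_\beta\to C^0_{\beta-2}$ on $\{\overline M_t\}_{t\in[-t_0,0)}$ has a bounded linear right inverse $\mathcal R$. No initial condition is imposed. Choose cutoffs, depending only on $\xi$, with
\begin{align*}
\chi_0&=0\text{ on }\{\xi\le\delta\},&\chi_0&=1\text{ on }\{\xi\ge2\delta\},\\
\chi_1&=1\text{ on }\{\xi\le3\delta\},&\chi_1&=0\text{ on }\{\xi\ge4\delta\}.
\end{align*}
Below, $\mathcal R_\Sigma$ is applied separately near each $p$. Let $\mathcal Y\subset C^0_{\beta-2}$ be the closed subspace of functions vanishing on $\{\xi\le3\delta\}$.

Given $f\in C^0_{\beta-2}$, cut it off between $\xi=4\delta$ and $\xi=5\delta$, and extend it to $t<-t_0$ by a bounded linear extension operator. Call the result $\tilde f$. Then $f-\Lin(\chi_1\mathcal R_\Sigma\tilde f)\in\mathcal Y$. So it suffices to invert $\Lin$ on $\mathcal Y$.

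Let $f\in\mathcal Y$. Cap off the part $\{\xi\ge\delta/2\}$ of the surface with disks, and extend $\Lin$ to a uniformly parabolic operator on the resulting closed surface. Extend $f$ by zero and solve $\Lin v_0=f$ there with $v_0(\cdot,-t_0)=0$. The Schauder estimates bound $v_0$ in $C^{2,\alpha}$ by $C\|f\|$, with $C$ independent of $t_0$. Since $v_0$ vanishes initially, interpolation bounds $v_0$ and $\nabla v_0$ in $C^{0,\alpha}$ by $Ct_0^{1/2}\|f\|$.

The commutator $g=[\Lin,\chi_0]v_0$ is of first order in $v_0$. It is supported in $\{\delta\le\xi\le2\delta\}$ and vanishes at $t=-t_0$. Extended by zero, it is a function on the flows $p+\Sigma_t$, $t<0$, with $\|g\|_{0,\beta-2}\le Ct_0^{1/2}\|f\|$. Now
\[
\Lin\big(\chi_0v_0-\chi_1\mathcal R_\Sigma g\big)=f-[\Lin,\chi_1]\mathcal R_\Sigma g .
\]
The last term belongs to $\mathcal Y$ and has norm at most $Ct_0^{1/2}\|f\|$. For small $t_0$ a Neumann series proves the claim. We fix such a $t_0$.

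\emph{Step 3: Fixed point.}
Let $\chi$ be a cutoff on $\R$ with $\chi=1$ on $[-2,0]$ and $\chi=0$ on $(-\infty,-3]$. Put $f_1=\chi(t/t_1)\mathcal N(0)$. By Step 1, $\|f_1\|_{0,\beta-2}\le Ct_1^{1-\alpha/2}$. For small $t_1$, \eqref{quad} and the contraction principle give a solution of
\[
v=-\mathcal R\big(f_1+\mathcal Q(v)\big),\qquad\|v\|_{2,\beta}\le Ct_1^{1-\alpha/2}.
\]
Then $\mathcal N(v)=\mathcal N(0)-f_1$, which vanishes for $t\ge-2t_1$. So the graph $M_t$ of $v$ is an embedded MCF for these times. Interior estimates give higher derivative bounds on $[-t_1,0)$. Properties (i)--(iii) follow from the bound on $v$ when $t_1$ is small.
\end{proof}

\section{Steering through the singular time}\label{steer}
In this section we show that a small perturbation can hand each singular point to whichever phase we like.

Let $M_t$ be as in Theorem \ref{realization}. For $-t_1\le t\le0$ let $d(\cdot,t)$ be the signed distance to $M_t$, positive inside, and put $\Omega_0^\pm=\{\pm d(\cdot,0)>0\}$. Given $\sigma:\Pp\to\{+,-\}$, choose a smooth function with values in $[-1,1]$ that equals $\sigma(p)1$ on $B_{2\delta}(p)$. Let $\Omega^s$ be the domain bounded by the outward normal graph of $s$ times this function over $M_{-t_2}$. We start its flow at time $-t_2$ and denote its phases by $U^\pm$.

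\begin{prop}[Independence of the singular points]\label{steering}
If $t_2\in(0,t_1)$ is small enough, the following hold for every $\sigma$:
\begin{enumerate}[(i)]
\item Each compact subset of $\Omega_0^\pm$ lies in $U_0^\pm$ for all small $s>0$.
\item For all small $s>0$ and all $p\in\Pp$, the closure of $\Omega_0^{\sigma(p)}\cap B_{\delta/2}(p)$ lies in $U_0^{\sigma(p)}$. In particular $p\in U_0^{\sigma(p)}$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat $U^+$. For $U^-$, replace $d$ by $-d$. All constants below depend on the flow $M_t$, but not on $t_2$, $\sigma$ or $s$.

For some $c_0>0$, the function $d$ is smooth on $\{|d|\le c_0\varrho,\ t<0\}$. There
\[
|\nabla^2d|\le C\varrho^{-1},\qquad\nabla^2d(\nabla d,\cdot)=0,\qquad d_t-\Delta d=\sum_i\frac{d\,\kappa_i^2}{1+d\,\kappa_i},
\]
where the $\kappa_i$ are the suitably signed principal curvatures at the nearest point of $M_t$. Suppose $|f|\le c_0\varrho$ and $|\nabla f|\le1/2$. Then on its zero set the function $\varphi=d-f$ has nonzero gradient and satisfies
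\begin{equation}\label{basic}
\varphi_t-\F\varphi\le-f_t+C_0\big(|\nabla^2f|+\varrho^{-1}|\nabla f|^2+\varrho^{-2}|f|\big),
\end{equation}
for some $C_0\ge1$.

\emph{Step 1: The perturbation stays of size $s$ away from $\Pp$.}
Let $q=\xi^2+\kappa|t|$ and $\psi=q^{-m}$, with $m,\kappa\ge1$. Then $\varrho^2\le q\le\kappa\varrho^2$, and
\[
\psi_t=m\kappa\,\psi/q,\qquad|\nabla\psi|\le Cm\,\psi/\sqrt q,\qquad|\nabla^2\psi|\le Cm^2\psi/q .
\]
If $f$ is a positive multiple of $\psi$, then wherever $f\le\varrho$ the right side of \eqref{basic} is at most
\[
(f/q)\big(-m\kappa+Cm^2+C_0\kappa\big).
\]
Take $m=2C_0$, and then $\kappa$ so large that this is negative. Take $c_1\le\min(c_0,1)$ so small that $f\le c_1\varrho$ implies $|\nabla f|\le1/2$. Thus $d-f$ satisfies condition (ii) of Lemma \ref{barrier} wherever $f\le c_1\varrho$.

Choose $C_1$ with $C_1\psi>1$ on $\R^3\times[-t_1,0)$, and define the small scale $\lambda$ by $C_1s=c_1\lambda^{2m+1}$. For $t\le-\lambda^2$ we have $C_1s\psi\le c_1\lambda\le c_1\varrho$. At time $-t_2$ we have $\{d>s\}\subset U^+$. Lemma \ref{barrier} gives
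\begin{equation}\label{early}
\{d\ge C_1s\psi\}\subset U^+\quad\text{for }-t_2\le t\le-\lambda^2.
\end{equation}
In particular $\{d\ge\lambda\}\subset U^+$ at time $-\lambda^2$. Since $|\vec H|\le C|t|^{-1/2}$, the function $d$ changes by at most $C\lambda$ during $[-\lambda^2,0]$. So (L1) gives $C_2\ge1$ with
\begin{equation}\label{late}
\{d\ge C_2\lambda\}\subset U^+\quad\text{for }-\lambda^2\le t\le0 .
\end{equation}
As $\lambda\to0$ when $s\to0$, this proves (i).

We now improve \eqref{late} away from $\Pp$. Fix $R\ge\max(\sqrt\kappa,\,2^mC_2/c_1)$, and for $-\lambda^2\le t<0$ consider
\[
\{\xi\ge R\lambda,\ d\ge f\},\qquad f=C_2\lambda\,(2R^2\lambda^2)^m\psi .
\]
On $\{\xi\ge R\lambda\}$ we have $f\le2^mC_2\lambda\le c_1\varrho$. On $\{\xi=R\lambda\}$ we have $f\ge C_2\lambda$, so this part of the boundary lies in $U^+$ by \eqref{late}. Moreover $f$ is a fixed multiple, at least one, of $C_1s\psi$. So the initial slice lies in $U^+$ by \eqref{early}, and Lemma \ref{barrier} applies. Together with \eqref{early}, we obtain $C_3$ such that for small $s$
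\begin{equation}\label{far}
\{\xi\ge\delta/2,\ d\ge C_3s\}\subset U^+\quad\text{for }-t_2\le t<0 .
\end{equation}

\emph{Step 2: The sign on $\partial B_\delta(p)$.}
Let $\sigma(p)=+$. On the shell $\delta/2\le|x-p|\le3\delta/2$ take
\[
f=s\Big(-\frac12+\frac{4(C_3+1)}{\delta^2}\big(|x-p|-\delta\big)^2+C_4(t+t_2)\Big).
\]
As long as $C_4t_2\le1/4$, the right side of \eqref{basic} is at most $s(C-C_4)$, with $C$ independent of $C_4$. Fix $C_4>C$ and require $t_2\le1/(4C_4)$.

At time $-t_2$, the phase $U^+$ contains the part of the shell where $d>-s$, hence the part where $d\ge f$. On the two boundary spheres $f\ge C_3s$, so \eqref{far} applies. By Lemma \ref{barrier}, for small $s$,
\begin{equation}\label{sphere}
\{d\ge-s/4\}\cap\partial B_\delta(p)\subset U^+\quad\text{for }-t_2\le t<0 .
\end{equation}

\emph{Step 3: The sign in $B_\delta(p)$.}
Let $e\in\R^3$ with $|e|<s/4$. The translate $M_t+e$ is a MCF. The set $(\Omega_t+e)\cap\overline B_\delta(p)$ lies in $U^+$ initially, and on $\partial B_\delta(p)$ by \eqref{sphere}. Hence it lies in $U^+_t$ for all $t<0$. Indeed, on a compact time interval one may apply Lemma \ref{barrier} with $\varphi=d(x-e,t)+\varepsilon\exp(-Ct)$, for $C$ large and $\varepsilon$ small, using \eqref{basic}.

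Taking the union over $e$, we get $\{d>-s/4\}\cap B_\delta(p)\subset U^+$ for $t<0$. If $x$ is in the closure of $\Omega_0^+\cap B_{\delta/2}(p)$, it follows that $B_{s/8}(x)\subset U^+_t$ for all $t<0$ close to $0$. By (L1), $x\in U^+_0$.
\end{proof}

\section{The foam}\label{foam}
In this section we define the foam, with layers of unit thickness, and show how its switches decide the phase.

\subsection{Layers and switches}
Choose $w:\R^2\to[0,1/2]$, smooth and positive away from $0$, with
\[
w=h\ \text{ for }r\le1,\qquad w\le r/200,\qquad w=1/2\ \text{ for }r\ge200 .
\]
Fix $a\in(0,1/4]$ with $w\ge2a\min(r,1)$. For $K\ge1000$ and $j\in\mathbb Z$ put
\[
\mathbb L_j=K\mathbb Z^2+(jK/2,0),\qquad r_j(x')=\dist(x',\mathbb L_j),\qquad w_j(x')=\min_{y\in\mathbb L_j}w(x'-y).
\]
The \emph{sheet} $S_j$ is the graph
\[
z=j+\tfrac12+w_j(x')-w_{j+1}(x').
\]
Where $r_j\le200$ it is given by $z=j+w_j$. Where $r_{j+1}\le200$ it is given by $z=j+1-w_{j+1}$. Elsewhere it is flat. We fix $K$ so large that
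\begin{equation}\label{sheetarea}
\text{the area of $S_j$ over a period square is at most }\tfrac54K^2 .
\end{equation}

The \emph{$j$th layer} is the closed region between $S_{j-1}$ and $S_j$. It contains the plane $\{z=j\}$. Its \emph{switches} are the points $p\in\mathbb L_j\times\{j\}$, and near each of them it equals $p+\{|z|\le h\}$. Let $P^+$ be the union of the even layers and $P^-$ that of the odd layers.

We use two kinds of closed sets: the \emph{membrane} of the $j$th layer and the \emph{plug} at a switch $p$,
\[
G_j=\{|z-j|\le a\min(r_j,1)\},\qquad D_p=p+\{r/100\le|z|\le1\}.
\]
Apart from switches, $G_j$ lies in the interior of the $j$th layer. If $p$ is a switch of that layer, then $D_p\setminus\{p\}$ lies in the interiors of the two adjacent layers.

Let $\mathcal G^+$ be the union of the membranes of the even layers and the plugs at the switches of the odd layers. Define $\mathcal G^-$ with the parities reversed. Then, apart from switches, $\mathcal G^\pm$ lies in the interior of $P^\pm$. Near each switch it is a closed cone meeting $\partial P^\pm$ only at the vertex.

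\subsection{Membranes persist and holes open}
Set $T_*=25+8K$. In the next two lemmas $U$ is any phase defined from time $0$ on.

\begin{lemma}[Membranes persist]\label{membrane}
There is a constant $L$ such that if $y\in\R^2$ and $G_j\cap\{|x'-y|\le L\}\subset U_0$, then
\[
\{|x'-y|\le K+5,\ z=j\}\subset U_t\quad\text{for }0\le t\le T_* .
\]
\end{lemma}

\begin{proof}
Translate $(y,j)$ to the origin, and put $t_*=a^2/100$. If $|x'|\le L-1$ and $r_j(x')\ge1/2$, then $B_{a/4}(x',0)\subset U_0$. By (L1),
\begin{equation}\label{segment}
\{x'\}\times[-a/8,a/8]\subset U_t\quad\text{for }0\le t\le t_* .
\end{equation}
At a switch $(p',0)$ with $|p'|\le L-2$, use the barrier
\[
\Big\{|x'-p'|\le\tfrac12,\ \ |z|\le\varepsilon+\tfrac a4\big(|x'-p'|^2+t\big)\Big\},\qquad0\le t\le t_* .
\]
For $\varepsilon=0$ its initial slice lies in the membrane. Since $U_0$ is open, it lies in $U_0$ for small $\varepsilon>0$. Its lateral boundary lies in $U$ by \eqref{segment}. On the top and bottom we have $\varphi_t=a/4$ and $\F\varphi\ge a/2$, because the horizontal projection has trace at least one on every plane. So the barrier lies in $U$.

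Put $b=at_*/8$. We have shown that $\{r\le L-3,\ z=0\}\subset U_t$ for $t\le t_*$, and that $\{r\le L-3,\ |z|\le2b\}\subset U_{t_*}$.

Now let $L=K+9+(3+b^{-1})T_*$. For $t_*\le t\le T_*$ and $|z|<\pi b/2$ put
\[
\varphi=L-3-(3+b^{-1})(t-t_*)+b\log\cos(z/b)-\sqrt{1+r^2}.
\]
The set $\{\varphi\ge0\}$ is compact, starts inside $U_{t_*}$, and always contains the required disk. The gradient of $\varphi$ vanishes only at $x=0$, where $\varphi>0$. The horizontal part of the gradient has length at most one, so $1-\nu_z^2\le\cos^2(z/b)$. Hence
\[
\F\varphi\ge-\frac{1-\nu_z^2}{b\cos^2(z/b)}-2\ge-b^{-1}-2>\varphi_t ,
\]
and Lemma \ref{barrier} applies.
\end{proof}

\begin{lemma}[Holes open]\label{hole}
Let $p=(p',j)$ be a switch. Suppose that $D_p\subset U_0$, and that the two disks $\{|x'-p'|\le K+5,\ z=j\pm1\}$ lie in $U_t$ for $0\le t\le T_*$. Then
\[
\{|x'-p'|\le K,\ |z-j|\le1\}\subset U_{T_*}.
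\]
\end{lemma}

\begin{proof}
Translate $p$ to the origin. We use three barriers.

First, let $\omega=(r^2+6t+\varepsilon)^{1/2}$ and consider $\{\omega/100\le|z|\le1\}$. It starts inside $D_p$, and its points with $|z|=1$ lie in the two disks. For $\varphi=100|z|-\omega$ we have $\varphi_t=-3/\omega$ and $\F\varphi\ge-2/\omega$. Applying Lemma \ref{barrier} and letting $\varepsilon\to0$ gives
\begin{equation}\label{thin}
\big\{\tfrac1{100}\sqrt{r^2+6t}<|z|\le1\big\}\subset U_t\quad\text{for }0\le t\le T_* .
\end{equation}

Second, let $\gamma=3/100$ and $s=\sqrt{t+\varepsilon}$. For $0\le t\le25$ consider
\[
\{|z|\le\gamma s,\ r\le R\},\qquad R=s+\frac{z^2}{2\gamma s}.
\]
As $0\in U_0$, it starts inside $U_0$ when $\varepsilon$ is small. On its lids $|z|=\gamma s$ we have $r^2+6t<9s^2$, so the lids lie in $U$ by \eqref{thin}. On its side $|R_z|\le1$ and $R\ge s$, so
\[
\frac{R_{zz}}{1+R_z^2}-\frac1R\ge\frac1{2\gamma s}-\frac1s>\frac1{2s}\ge R_t .
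\]
This is \eqref{rot}. Hence $\{r\le5,\ |z|\le0.15\}\subset U_{25}$. Since $\sqrt{175}<15$, adding \eqref{thin} gives $\{r\le5,\ |z|\le1\}\subset U_{25}$.

Third, for $25\le t\le T_*$ consider
\[
\{|z|\le1,\ r\le R\},\qquad R=4+\frac{t-25}8+\frac{z^2}2 .
\]
It starts inside $U_{25}$, and its lids lie in the two disks. Inequality \eqref{rot} holds because $\frac18<\frac12-\frac14$. At time $T_*$ we have $R\ge K$.
\end{proof}

\section{Existence of the universal surface}\label{exist}
In this section we prove Theorem \ref{main2} and Corollary \ref{total}. By parabolic scaling we may assume $\ell=1$. The last assertion of the theorem then concerns $X=\emptyset$ and $Y$ a ball of radius at least one, which we call the \emph{ball case}.

\subsection{The initial domain}\label{construction}
Choose domains $X'$ and $Y'$ with
\[
[X]_1\subset X'\subset[X]_2,\qquad[Y]_{3K}\subset Y'\subset[Y]_{3K+1},
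\]
whose boundaries miss the switches and are transverse to the sheets. Let $\hat\Omega$ be $(P^+\cap Y')\cup X'$ with its edges rounded off in very small neighborhoods. We round by adding material along $\partial X'$ and by removing material along $\partial Y'$.

In the ball case we take $X'=\emptyset$ and $Y'$ a concentric ball. We also keep only the component containing $P^+\cap[Y]_2$. This makes sense: each point of an even layer is joined vertically to the midplane of that layer, and consecutive even midplanes are joined within $P^+$ by a vertical segment through any switch between them. Each point of the open odd layers can similarly be joined to infinity within its layer. So in the ball case both $\hat\Omega$ and its complement are connected.

In every case $\hat\Omega$ is a conical domain whose singular set $\Pp$ consists of the switches on its boundary, and
\[
P^+\cap[Y]_2\subset\hat\Omega\subset P^+\cup[X]_3 .
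\]
Apart from points of $\Pp$, the set $\mathcal G^+\cap Y$ therefore lies in the interior of $\hat\Omega$, and the closure of $\mathcal G^-\setminus[X]_4$ lies in its exterior. On both sets $\dist(\cdot,\partial\hat\Omega)\ge c\,\xi$ for some $c>0$.

Apply Theorem \ref{realization} with $\eta$ so small that the graphs interpolating between $\partial\hat\Omega$ and $M_0$ meet these two sets only in $\Pp$. Then
\begin{equation}\label{contain}
\mathcal G^+\cap Y\subset\Omega_0^+\cup\Pp,\qquad\mathcal G^-\setminus[X]_4\subset\Omega_0^-\cup\Pp .
\end{equation}
We also take $\eta$ so small that the graph map moves points by less than $1/2$ and increases area by a factor of at most $6/5$.

Define
\[
\Omega=\Omega_{-t_2},
\]
where $t_2<1$ is small enough that Proposition \ref{steering} applies and $X\subset\Omega\subset[Y]_{3K+2}$.

In the ball case, $\Sigma\cap B_R$ is connected for large $R$, so it divides $B_R$ into two connected pieces. By Theorem \ref{realization}(iii), $\Omega$ and its complement are connected, and hence so is $\partial\Omega$. Also $\Ha\mres M_t\to\Ha\mres M_0$ as $t\to0$. So for small $t_2$ we have
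\begin{equation}\label{localarea}
\Ha(\partial\Omega\cap B_1(x))\le C\quad\text{for all }x,
\end{equation}
with $C$ independent of the radius of $Y$.

\subsection{Setting the switches}
As in Section \ref{steer}, we start flows at time $-t_2$.

\begin{prop}\label{switches}
For each $\sigma:\Pp\to\{+,-\}$ there is a sequence of non-fattening domains, converging smoothly to $\Omega$, whose phases satisfy the following:
\begin{enumerate}[(i)]
\item $U_0^+$ contains every point of $\mathcal G^+\cap Y$ at distance at least $1/2$ from $\sigma^{-1}(-)$.
\item $U_0^-$ contains every point of $\mathcal G^-\setminus[X]_4$ at distance at least $1/2$ from $\sigma^{-1}(+)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{contain}, the set in (i) is covered by a compact subset of $\Omega_0^+$ together with the closures of the sets $\Omega_0^+\cap B_{\delta/2}(p)$ with $\sigma(p)=+$. Proposition \ref{steering} puts it in $U_0^+$ for the domains $\Omega^s$ with $s$ small. The same applies to the closure of the set in (ii). By (L2) and (L3) we may replace $\Omega^s$ with an arbitrarily close non-fattening domain.
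\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Given $E$, let $\sigma(p)=+$ exactly when $p\in E$, and take the domains of Proposition \ref{switches}. Put $L'=L+K+4$.

Let $x\in[E]_{-L'}$. Choose an odd $j$ with $|z-j|\le1$ and a switch $p=(p',j)$ with $|x'-p'|\le K$. Consider the plug $D_p$ and the parts of the membranes $G_{j\pm1}$ within horizontal distance $L$ of $p$. They lie in $\mathcal G^+\cap\overline B_{L'-1}(x)$, and hence in $U_0^+$. Lemma \ref{membrane}, applied to both membranes, gives the disks required in Lemma \ref{hole}. Thus $x\in U^+_{T_*}$.

With the parities reversed, the same argument shows that $x\in U^-_{T_*}$ whenever $\dist(x,E)>L'+4$. This is \eqref{target} for a suitable $\Lambda$, and the elapsed time is $T=t_2+T_*$.

In the ball case with radius $1/\ell$, \eqref{localarea} bounds the area of $\partial\Omega$ by $C\ell^{-3}$. After scaling by $\ell$ this becomes $C/\ell$.
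\end{proof}

\begin{proof}[Proof of Corollary \ref{total}]
Let $x\in[Y]_{-\Lambda\ell}\setminus[X]_{\Lambda\ell}$. Taking $E=Y$ and $E=X$, we see that arbitrarily small perturbations of $\Omega$ put $(x,T)$ in either phase. By (L2) it lies in neither phase of $\Omega$ itself. The second assertion follows from the ball case by a slight rescaling.
\end{proof}

\section{Multiplicity one and smooth convergence}\label{smooth}
In this section we prove Theorem \ref{main}. After scaling, assume that all the $N^i$ lie in $B_{1/2}$.

Let $\Omega^\ell$ be the domain constructed in Section \ref{construction} for the ball of radius $1/\ell$, scaled by $\ell$. It does not depend on the $N^i$. Flows now start at time zero. The flow of $\partial\Omega^\ell$ is first singular at time $\tau_\ell=\ell^2t_2$, and we put $T_\ell=\tau_\ell+\ell^2T_*$.

It suffices to treat a single surface $N=\partial E$, whose flow $N_t=\partial E_t$ is smooth on $[0,T]$, and to show that $M=\partial\Omega^\ell$ works for all small $\ell$. The flow $N_t$ is smooth up to some time $T'>T$.

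\subsection{A single sheet over a disk}
We may assume that each component of $N$ contains a horizontal disk. Indeed, in coordinates centered at its highest point, the component is locally the graph of a function $f=O(r^2)$. Replace $f$ by $(1-\chi(x'/\lambda))f$, where $\chi$ is a cutoff equal to $1$ near $0$. As $\lambda\to0$, the modified surfaces converge to $N$ in $C^1$ with bounded curvature. So their flows converge to $N_t$ smoothly on compact subsets of $(0,T']$.

For each component choose a cylinder
\[
Q=\{|x'-x_0'|<2\rho,\ |z-z_0|<2\rho\}\subset B_1
\]
in which $N$ is the disk $\{z=z_0\}$. We take these cylinders disjoint. For each of them fix a smooth function $\phi=\phi_1(x')\phi_2(z)\ge0$, supported in the concentric cylinder of half the size, with $\phi_1\not\equiv0$ and $\phi_2=1$ near $z_0$.

\begin{lemma}\label{onesheet}
For each small $\ell$ there is a sequence of non-fattening domains, converging smoothly to $\Omega^\ell$, whose phases and outermost flows $\mu_t$ satisfy the following, with $C$ independent of $\ell$:
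\begin{enumerate}[(i)]
\item $[E]_{-C\ell}\subset U^+_{T_\ell}$ and $\R^3\setminus[E]_{C\ell}\subset U^-_{T_\ell}$.
\item $\mu_{T_\ell}(\R^3)\le C$.
\item $\mu_{T_\ell}(\phi)\le\frac32\int_N\phi+C\ell$ for each of the functions $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a switch the sign $+$ if it lies in $E$ and $-$ otherwise, with one adjustment. In each cylinder $Q$, move the height at which the sign changes by at most $3\ell$, so that the change occurs between layers $j$ and $j+1$ \emph{each of which receives the sign of its own phase}. Thus $j$ is even if $E$ lies below the disk, and odd if $E$ lies above it. Take the domains of Proposition \ref{switches} for these signs. The signs are those of a set that differs from $E$ only within $3\ell$ of $N$. So the proof of Theorem \ref{main2} gives (i).

By \eqref{localarea} and \eqref{mass2}, after discarding finitely many domains,
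\begin{equation}\label{unitmass}
\mu_t(B_\ell(x))\le C\ell^2\quad\text{for all }x\text{ and }0\le t\le T_\ell .
\end{equation}
By (i), the support of $\mu_{T_\ell}$ is covered by $C\ell^{-2}$ such balls. This proves (ii).

For (iii), suppose that $E$ lies below the disk; the other case is symmetric. We work near $\spt\phi$, which for small $\ell$ is much farther than $L'\ell$ from $\partial Q$. Let $Z=\{j\ell\le z\le(j+1)\ell\}$.

By Proposition \ref{switches}, at time $\tau_\ell$ the phase $U^+$ contains the membranes of the even layers of index at most $j$, and the plugs of the odd layers of index less than $j$. The corresponding statement holds for $U^-$ from layer $j+1$ upward. We draw two conclusions.
\begin{itemize}
\item By Lemma \ref{membrane}, the two planes bounding $Z$ are disjoint from $\spt\mu_t$ for $\tau_\ell\le t\le T_\ell$. So $\phi\,1_Z$ is smooth near the support of the flow, and may be used in \eqref{mass1}.
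\item By Lemma \ref{hole}, at time $T_\ell$ everything below $Z$ lies in $U^+$ and everything above $Z$ lies in $U^-$.
\end{itemize}
By \eqref{unitmass}, $\mu_t(Z\cap\spt\phi)\le C$. Therefore
\begin{equation}\label{slab}
\mu_{T_\ell}(\phi)=\mu_{T_\ell}(\phi\,1_Z)\le\mu_{\tau_\ell}(\phi\,1_Z)+C\ell^2 .
\end{equation}

Let $M_*$ be the slice at time $\tau_\ell$ of the smooth flow of $\partial\Omega^\ell$. Along our sequence of domains, $\mu_t$ converges to that smooth flow for each $t<\tau_\ell$. Apply \eqref{mass1} on $[t,\tau_\ell]$ and let $t\to\tau_\ell$. We find that every limit of the measures $\mu_{\tau_\ell}$ is at most $\Ha\mres M_*$. The function $\phi\,1_Z$ is upper semicontinuous, so far enough along the sequence
\[
\mu_{\tau_\ell}(\phi\,1_Z)\le\int_{M_*\cap Z}\phi+\ell .
\]
The planes bounding $Z$ lie in membranes. By the choice of $\eta$, the part of $M_*\cap Z$ in $\spt\phi$ is thus contained in the graph over the single sheet $\ell S_j$. By \eqref{sheetarea}, the last integral is at most $\frac65\cdot\frac54\int_N\phi+C\ell$. With \eqref{slab} this proves (iii).
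\end{proof}

\subsection{Completion of the proof}

\begin{prop}\label{converge}
Let $\ell\to0$ along a sequence. For each $\ell$ let $\mu^\ell$ be either outermost flow of any of the domains in Lemma \ref{onesheet}. Then $\mu^\ell$ converges to $N_t$ smoothly, with multiplicity one, on compact subintervals of $(0,T')$.
\end{prop}

\begin{proof}
By Lemma \ref{onesheet}(ii) and (B2), every subsequence of the flows $t\mapsto\mu^\ell_{T_\ell+t}$ has a further subsequence converging to an integral Brakke flow $\mu_t$, $t\ge0$. Since $T_\ell\to0$, it suffices by (B2) to show that $\mu_t=\Ha\mres N_t$ for $0<t<T'$.

Compare with the smooth flows of surfaces parallel to $N$, using Lemma \ref{onesheet}(i). For each $\varepsilon>0$ and all small $\ell$ we get
\begin{equation}\label{squeeze}
[E_t]_{-\varepsilon}\subset U^+_t,\qquad\R^3\setminus[E_t]_\varepsilon\subset U^-_t\qquad\text{for }T_\ell\le t\le T' .
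\end{equation}
The support of $\mu^\ell$ separates the two phases. So these supports converge to the spacetime track of $N_t$. By upper semicontinuity of Gaussian density, the support of $\mu$ in $0<t<T'$ is exactly this track.

For almost every $t$, the measure $\mu_t$ is that of an integral varifold carried by $N_t$. Its first variation is given by a mean curvature vector, which is perpendicular to $N_t$ (\cite[5.8]{Br}). By the constancy theorem, its multiplicity is constant on each component.

Fix a component and call the multiplicity $\theta(t)$. The mass on this component is nonincreasing, the area of the component is continuous, and $\theta$ is integer valued. So $\theta$ is nonincreasing. It never vanishes, since the support of $\mu$ is the whole track. On the other hand, Lemma \ref{onesheet}(iii) and \eqref{mass1} give, for almost every small $t$,
\[
\theta(t)\int_{N_t}\phi=\mu_t(\phi)\le\frac32\int_N\phi+Ct .
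\]
So $\theta(t)=1$ for almost every small $t$, and hence for almost every $t$. By \eqref{mass1}, $\mu_t=\Ha\mres N_t$ for all $0<t<T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{converge}, the following holds for every sufficiently small $\ell$. For each domain in Lemma \ref{onesheet}, both outermost flows are, on an interval slightly larger than $[\epsilon,T]$, smooth multiplicity one graphs $\Gamma^\pm_t$ over $N_t$ of $C^k$ norm at most $\epsilon$. Fix such an $\ell$, and put $M=\partial\Omega^\ell$. This surface is connected, as shown in Section \ref{construction}.

By \eqref{squeeze}, $U^+_t$ is the open region inside $\Gamma^+_t$, and $U^-_t$ is the open region outside $\Gamma^-_t$. The level set flow is the closed region between the two graphs. The domain is non-fattening, so $\Gamma^+_t=\Gamma^-_t$. This proves (b).

Finally, let the domains converge to $\Omega^\ell$. By (B2), a subsequence of their outermost flows converges to a unit-regular integral Brakke flow starting from $\Ha\mres M$. We may assume $k\ge2$, so that by interior estimates the graphs converge smoothly on $[\epsilon,T]$. This proves (a).
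\end{proof}

\section{The linearized flow on $\Sigma$}\label{appendix}
In this section we prove Proposition \ref{model}. The spectral splitting used below is standard (cf.\ \cite{CM}, \cite{CCMS}, \cite{Ch}).

Put $y=x/\sqrt{-t}\in\Sigma$ and $\tau=-\log(-t)\in\R$, and write
\[
v=|t|^{\beta/2}V(y,\tau),\qquad f=|t|^{\beta/2-1}F(y,\tau).
\]
The equation $\Lin v=f$ becomes
\begin{equation}\label{rescaled}
V_\tau=JV+F,\qquad J=\mathcal L+|A|^2+\frac\beta2,\qquad\mathcal L=\Delta_\Sigma-\frac12\,y\cdot\nabla .
\end{equation}
Assume $\|f\|_{0,\beta-2}\le1$. Then $|F|\le(1+|y|^2)^{\beta/2-1}\le1$.

All integrals below are over $\Sigma$, with weight $e^{-|y|^2/4}$. On a self-shrinker $\mathcal L|y|^2=4-|y|^2$. Multiplying by $W^2$ and integrating by parts gives the well-known inequality
\begin{equation}\label{ecker}
\int|y|^2W^2\le16\int|\nabla W|^2+8\int W^2 .
\end{equation}
So the weighted space $H^1$ embeds compactly in $L^2$. Since $|A|$ is bounded, $J$ is self-adjoint, with discrete spectrum bounded above. Choose $\beta\in(1,2)$ so that $0$ is not an eigenvalue. Let $\Pi_\pm$ be the projections onto the positive and negative spectral subspaces, and define
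\[
V(\tau)=\int_{-\infty}^\tau e^{(\tau-s)J}\Pi_-F(s)\,ds-\int_\tau^\infty e^{(\tau-s)J}\Pi_+F(s)\,ds .
\]
This solves \eqref{rescaled} and depends linearly on $F$. It lies in $L^2_{loc}(\R;H^1)\cap H^1_{loc}(\R;L^2)$, and $\sup_\tau\|V(\tau)\|_{L^2}\le C$. By interior estimates, for each $R$,
\begin{equation}\label{inner}
|V|\le C_R\quad\text{on }\{|y|\le R+1\}\times\R .
\end{equation}

Since $|A|^2=O(|y|^{-2})$, for each real $\gamma$ we have
\[
J|y|^\gamma=\frac{\beta-\gamma}2|y|^\gamma+O(|y|^{\gamma-2})\quad\text{as }|y|\to\infty .
\]
Put $b=|y|^\beta-\kappa|y|^{\beta-2}$. Choosing first $\kappa$ and then $R$ large, we obtain
\[
b\ge1,\qquad Jb\le-|y|^{\beta-2}\le-|F|\qquad\text{on }\{|y|\ge R\}.
\]
Let $W=(\pm V-(C_R+1)b)_+$ on $\{|y|\ge R\}$. By \eqref{inner} it vanishes near $|y|=R$, and we extend it by zero. It is a subsolution of $W_\tau=JW$, and it is bounded in $L^2$ uniformly in $\tau$. By \eqref{ecker},
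\[
\frac12\frac d{d\tau}\int W^2\le-\int|\nabla W|^2+\big(\sup|A|^2+1\big)\int W^2\le\Big(\sup|A|^2+\frac32-\frac{R^2}{16}\Big)\int W^2 .
\]
We may assume that $R$ was chosen so large that the last coefficient is negative. Integrating from $\tau=-\infty$ then gives $W\equiv0$.

Thus $|V|\le C(1+|y|^2)^{\beta/2}$, that is, $|v|\le C\varrho^\beta$. The interior Schauder estimates for $\Lin v=f$, on backward parabolic cylinders of radius comparable to $\varrho$, now give $\|v\|_{2,\beta}\le C$. We set $\mathcal R_\Sigma f=v$. \qed

\end{document}
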